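\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ab}{\mathfrak{A}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Coh}{Coh}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\title{Sharp Bogomolov--Gieseker inequalities on $\PP^n$}
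\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\ge3$ we determine the least discriminant of a semistable sheaf on $\PP^n$, over all ranks, on infinitely many intervals of slopes. As an application, we show that the syzygy bundles of the Veronese embeddings are determined among semistable reflexive sheaves by their rank and first two Chern classes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper, we find the sharp form of the Bogomolov--Gieseker inequality on $\PP^n$, for every $n\geq 3$, on a set of slopes which has positive lower density at each integer. We also construct bundles attaining the bound, and we classify them at an infinite sequence of slopes. On $\PP^2$ the sharp inequality is due to Dr\'ezet and Le Potier \cite{DLP}.

We work over $\CC$, and \emph{semistable} means torsion-free and slope-semistable. A sheaf of positive rank has slope $\mu=\ch_1/\ch_0$ and discriminant $\Delta=\frac12\mu^2-\ch_2/\ch_0$. For a rational number $\mu$, set
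\[
\delta_n(\mu)=\inf\{\Delta(F): F \text{ is semistable of slope } \mu \text{ on } \PP^n\}.
\]
Twisting and dualizing give $\delta_n(\mu)=\delta_n(\mu+1)=\delta_n(-\mu)$, and the classical inequality says that $\delta_n\ge0$. The function $\delta_2$ is computed from the exceptional bundles. Gould \cite{Gou} classified the constructive exceptional bundles on $\PP^3$, observed that the method of \cite{DLP} breaks down there because $\Ext^2$ groups need not vanish, and left the sharp inequality as an open problem.

Improvements of the classical inequality were obtained by Li \cite{Li1} on Fano threefolds of Picard number one and by Koseki \cite{Kos} on hypersurfaces. Schmidt \cite{Sch} treated sheaves of low rank on $\PP^3$. The results below hold in all ranks and all dimensions $n\geq 3$, and they are attained.

\subsection{Semistable sheaves on $\PP^n$}
For an integer $N\ge4$, let $\epsilon_N=\frac12(N-\sqrt{N^2-4})$. Let $\Sigma_N$ consist of the rational numbers in $(\epsilon_N,1]$ together with the sequence $0,\frac1N,\frac N{N^2-1},\dots$ obtained by iterating $\epsilon\mapsto 1/(N-\epsilon)$.

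\begin{theorem}\label{A}
Let $n\ge3$, let $k\ge1$ be an integer, and put $N=\binom{n+k}{n}$. Then
\[
\delta_n(\mu)\ \ge\ \frac{\mu(\mu+k)}2\qquad\text{for}\qquad 0<\mu\le\frac{k}{N-2}.
\]
Equality holds, and is attained by a vector bundle, when $\mu=k/(N-1-\epsilon)$ with $\epsilon\in\Sigma_N$.
\end{theorem}

The case $k=1$ can be fed back into the proof. This gives a second family of intervals, which are much longer than those of Theorem \ref{A} when $k$ is large.

\begin{theorem}\label{B}
Let $n\ge3$, let $k\ge2$ be an integer, and let $0\le\theta\le\frac1{n-1}$. Put
\[
R=\binom{n+k}{n}+\theta\binom{n+k-1}{n-1}-1,\qquad d=\frac{k^2+(2k-1)\theta}{k+\theta}.
\]
Then
\[
\delta_n(\mu)\ \ge\ \frac{\mu(\mu+d)}2\qquad\text{for}\qquad 0<\mu\le\frac{k+\theta}{R}.
\]
Equality holds at $\mu=(k+\theta)/R$, and is attained by a vector bundle, when $\theta=1/(n-\epsilon)$ with $\epsilon\in\Sigma_{n+1}$.
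\end{theorem}

On $\PP^3$ the first extremal bundles are constructive exceptional bundles, but most of them are not exceptional; see Section \ref{explicit}. These theorems do not determine $\delta_n$ at every slope. Between the intervals they give only lower bounds, which are sharp enough to show that
\begin{equation}\label{asymp}
\liminf_{\mu\to0^+}\ \delta_n(\mu)\,\mu^{-\frac{n-2}{n-1}}=\tfrac12\,(n!)^{\frac1{n-1}}.
\end{equation}

Our application concerns the syzygy bundle $M_k=\ker\bigl(H^0(\OO(k))\otimes\OO\to\OO(k)\bigr)$.

\begin{theorem}\label{C}
In the notation of Theorem \ref{A}, let $F$ be semistable of slope $\mu=k/(N-1)$ and discriminant $\mu(\mu+k)/2$. Then $F^\vee$ is a direct sum of copies of $M_k$.
\end{theorem}

The usual way to bound the cohomology of a semistable sheaf is to restrict it to linear subspaces, as in the Le Potier--Simpson estimate \cite[Section 3.3]{HL}. This loses information, because the restriction can be unstable. We replace the cohomology of the restriction to $\PP^m$ by smaller numbers $h^i_m$. They satisfy the same basic inequalities, and for $m=1,2$ they are computed exactly by subobjects of the original sheaf on $\PP^n$.

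The construction draws on several earlier ideas. It is phrased in terms of Krause's cohomological length functions \cite{Kra}. Its inductive step imitates the formula for the rank of a linear matrix in noncommuting variables \cite{FR}, and was guided by Li's description of stability conditions by real-rooted polynomials \cite{Li2}. The resulting formula for $h^0_2$ resembles the Chern degree functions of Lahoz and Rojas \cite{LR}. Anghel and Chindea \cite{AC} give estimates in the opposite direction, bounding subsheaves in terms of cohomology.

Section \ref{prelim} fixes notation and recalls tilted hearts and length functions. We construct the numbers $h^i_m$ in Section \ref{length}. Theorems \ref{A} and \ref{B} are proved in Section \ref{bounds}, which ends with examples, and Theorem \ref{C} is proved in Section \ref{syz}.

\section{Preliminaries}\label{prelim}

\subsection{Slopes and tilted hearts}
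Throughout, $n\ge3$ and $D=D^b(\PP^n)$. We write $(r,c,e)=(\ch_0,\ch_1,\ch_2)$. The \emph{slopes} of a sheaf are the slopes of its Harder--Narasimhan factors, with torsion having slope $+\infty$. For a polynomial $p=p_0+p_1t+p_2t^2$ and $E\in D$, put
\[
\pr pE=p_0\,r(E)+p_1\,c(E)+2p_2\,e(E).
\]
If $r(E)>0$, this equals $r(E)\bigl(p(\mu(E))-2p_2\Delta(E)\bigr)$. The Bogomolov--Gieseker inequality \cite[Theorem 7.3.1]{HL} therefore gives
\begin{equation}\label{BG}
\pr{(t-x)(t-x')}{F}\le0\quad\text{if the slopes of the sheaf $F$ lie in }[x,x'].
\end{equation}
Let $\chi_m(E)$ be the Euler characteristic of the derived restriction of $E$ to a linear subspace $\PP^m$. Then $\chi_1=r+c$, and
\[
\chi_2(E(-j))=\pr{q_j}{E},\qquad q_j=\tfrac12(t-j+1)(t-j+2).
\]
If $F$ is torsion-free, then $e(F^\vee)=e(F^{\vee\vee})\ge e(F)$, since reflexive sheaves are locally free outside codimension three.

For $x\in\Z$, let $\Coh^x\subset D$ be the category of complexes $E$ with cohomology in degrees $-1$ and $0$, such that $\mathcal H^{-1}(E)$ has slopes $\le x$ and $\mathcal H^0(E)$ has slopes $>x$. It is the heart of a bounded t-structure \cite{HRS}, and $c\ge0$ on $\Coh^0$. If $K$ is a sheaf with slopes $\le x$ and $S\subset K[1]$ is a subobject in $\Coh^x$, then the quotient has the form $K'[1]$ for a sheaf $K'$, and
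\begin{equation}\label{four}
0\to\mathcal H^{-1}(S)\to K\to K'\to\mathcal H^0(S)\to0
\end{equation}
is exact.

\begin{lemma}\label{subquot}
The following hold in $\Coh^0$.
\begin{enumerate}
\item If $K$ has slopes in $[-\mu,0]$ and $K'[1]$ is a quotient of $K[1]$, then $K'$ has slopes in $[-\mu,0]$.
\item If $V$ is a sheaf with slopes in $(0,s]$, then so is every subobject of $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The last Harder--Narasimhan factor of $K'$ has slope $\le0$, so it receives no nonzero map from $\mathcal H^0(S)$. By \eqref{four} it receives a nonzero map from $K$.

(2) A subobject $S$ is a sheaf with positive slopes. The kernel of the map of sheaves $S\to V$ has slopes $\le0$, and its image has slopes $\le s$.
\end{proof}

\subsection{Kronecker modules}\label{kron}
A linear map $\tau:\CC^a\otimes\CC^N\to\CC^{\epsilon a}$ is a \emph{semistable Kronecker module} if
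\[
\dim\tau(W\otimes\CC^N)\ge\epsilon\dim W\quad\text{for all subspaces }W\subset\CC^a.
\]
This is an open condition, and it is preserved by direct sums with the same ratio $\epsilon$. Semistable modules with $a>0$ exist for every $\epsilon\in\Sigma_N$; these ratios come from the real and imaginary roots of the Kronecker quiver \cite{Dre,Kac}.

\subsection{Length functions}
Let $\Ab$ be the category of finitely presented contravariant linear functors from $D$ to vector spaces, and write $yE=\Hom(-,E)$. By a theorem of Freyd \cite{Fre}, $\Ab$ is abelian. The objects $yE$ are its projectives, and $y$ takes triangles to long exact sequences. In particular, every subobject of $yE$ is the image of $yA\to yE$ for some map $A\to E$. Since $D$ is a Krull--Schmidt category, objects of $\Ab$ have minimal projective resolutions.

Twisting extends to an exact functor on $\Ab$, given by $M(-1)(X)=M(X(1))$. A linear form on $\PP^n$ induces a natural map $M(-1)\to M$.

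\begin{definition}
A \emph{length function} assigns an integer $\lambda(M)\ge0$ to each $M\in\Ab$, is additive on short exact sequences, and satisfies $\lambda(yE[i])=0$ for each $E$ and $|i|\gg0$. We put
\[
h^i_\lambda(E)=\lambda(yE[i]),\qquad \psi_\lambda(E)=\sum_{i\le0}(-1)^ih^i_\lambda(E).
\]
\end{definition}

Let $E_1\to E\to E_2\to E_1[1]$ be a triangle, and let $C$ be the cokernel of $yE\to yE_2$. Every object of $\Ab$ arises in this way. The long exact sequence is a projective resolution
\begin{equation}\label{res}
\cdots\to yE_2[-1]\to yE_1\to yE\to yE_2\to C\to0,
\end{equation}
and hence
\begin{equation}\label{defect}
\lambda(C)=\psi_\lambda(E_1)+\psi_\lambda(E_2)-\psi_\lambda(E).
\end{equation}
The following converse is a form of a lemma of Krause \cite[Section 2]{Kra}. We include the short proof.

\begin{lemma}\label{krause}
Let $\psi$ be an integer-valued function on the isomorphism classes of $D$, additive on direct sums. Suppose that
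\begin{enumerate}
\item $\psi(E)\le\psi(E_1)+\psi(E_2)$ for every triangle $E_1\to E\to E_2\to E_1[1]$, and
\item $\psi(E[-i])=0$ and $\psi(E[i])+\psi(E[i-1])=0$ for each $E$ and $i\gg0$.
\end{enumerate}
Then $\psi=\psi_\lambda$ for a unique length function $\lambda$.
\end{lemma}

\begin{proof}
Put $h(yE)=\psi(E)+\psi(E[-1])$. The triangle $E[-1]\to0\to E$ shows that $h\ge0$. For $C\in\Ab$, choose a projective resolution $P_\bullet$ with $h(P_p)=0$ for $p\gg0$, such as \eqref{res}, and set $\lambda(C)=\sum(-1)^ph(P_p)$. Any such resolution is the direct sum of the minimal one and a split exact complex, and $h$ vanishes on both summands in large degrees. Thus $\lambda(C)$ is well defined. It is additive by the horseshoe lemma. Computing with \eqref{res} and using (1) shows that $\lambda\geq 0$. The sum defining $\psi_\lambda$ telescopes to $\psi$, and uniqueness follows from \eqref{defect}.
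\end{proof}

\section{Length functions associated to linear subspaces}\label{length}

We construct length functions $\lambda_n,\dots,\lambda_1$ by descending induction, and abbreviate $h^i_{\lambda_m}$ and $\psi_{\lambda_m}$ to $h^i_m$ and $\psi_m$. The number $h^i_m(E)$ will serve as a substitute for $h^i(E|_{\PP^m})$.

\begin{definition}\label{tower}
Set $\lambda_n(M)=\dim M(\OO)$, so that $h^i_n(E)=\dim H^i(\PP^n,E)$. Given $\lambda_m$, put
\[
\partial_m(M)=\lambda_m(M(-1))-\lambda_m(M),\qquad \kappa_m(E)=\max\{\partial_m(M):M\subset yE\}.
\]
Let $\lambda_{m-1}$ be the length function with
\begin{equation}\label{psi}
\psi_{m-1}(E)=\psi_m(E)-\psi_m(E(-1))+\kappa_m(E[1]).
\end{equation}
\end{definition}

The function $\partial_m$ is additive and integer-valued. The maximum exists and satisfies
\begin{equation}\label{kbounds}
\max\{0,\partial_m(yE)\}\le\kappa_m(E)\le h^0_m(E(-1)).
\end{equation}
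For the restriction to an actual hyperplane, \eqref{psi} holds with $\kappa_m(E[1])$ replaced by the dimension of the kernel of $H^1(E(-1))\to H^1(E)$.

\begin{lemma}
The length function $\lambda_{m-1}$ exists, and
\begin{equation}\label{hi}
h^i_{m-1}(E)=h^i_m(E)-h^i_m(E(-1))+\kappa_m(E[i])+\kappa_m(E[i+1]).
\end{equation}
\end{lemma}

\begin{proof}
We check the hypotheses of Lemma \ref{krause} for the right side of \eqref{psi}. Take a triangle $E_1\to E\to E_2\to E_1[1]$, and let $C$ be as in \eqref{res}, so that $C=\ker(yE_1[1]\to yE[1])$. Given $M\subset yE[1]$, let $M_1\subset yE_1[1]$ be its preimage and $M_2\subset yE_2[1]$ its image. Then $\partial_m(M)=\partial_m(M_1)-\partial_m(C)+\partial_m(M_2)$, so
\[
\kappa_m(E_1[1])+\kappa_m(E_2[1])-\kappa_m(E[1])\ge\partial_m(C).
\]
By \eqref{defect}, the corresponding expression for $\psi_m(E)-\psi_m(E(-1))$ equals $-\partial_m(C)$. Adding the two gives hypothesis (1).

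For a split triangle we have $C=0$, and taking direct sums of subobjects gives the reverse inequality. So $\kappa_m$ is additive on direct sums. Hypothesis (2) follows from \eqref{kbounds}. Finally, \eqref{hi} is the identity $h^i_{m-1}(E)=\psi_{m-1}(E[i])+\psi_{m-1}(E[i-1])$.
\end{proof}

\begin{lemma}\label{props}
For $E\in D$ we have $\sum_i(-1)^ih^i_m(E)=\chi_m(E)$, and the following inequalities hold.
\begin{enumerate}
\item $\psi_m(E)\le\psi_m(E(-1))+\psi_{m-1}(E)$.
\item $h^i_m(E)\le h^i_m(E(-1))+h^i_{m-1}(E)$.
\item $h^{i+1}_m(E(-1))\le h^{i+1}_m(E)+h^i_{m-1}(E)$.
\item $h^i_{m-1}(E)\le h^i_m(E)+h^{i+1}_m(E(-1))$.
\item $h^i_m(E)\le\dim H^i(E\otimes^{\mathbf L}\OO_\Lambda)$ for every linear subspace $\Lambda$ of dimension $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Everything except (5) is immediate from \eqref{psi}, \eqref{kbounds} and \eqref{hi}. For (5), let $H$ be a hyperplane, and let $z(E)$ be the value of $\lambda_m$ on the kernel of the map $yE(-1)\to yE$ given by its equation. For $M\subset yE$, this map sends $M(-1)$ into $M$, so $\partial_m(M)\le z(E)$. Thus $\kappa_m\le z$. By the long exact sequence, $h^i_m(E\otimes^{\mathbf L}\OO_H)$ is the right side of \eqref{hi} with $z$ in place of $\kappa_m$. Hence $h^i_{m-1}(E)\le h^i_m(E\otimes^{\mathbf L}\OO_H)$, and (5) follows by induction.
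\end{proof}

\begin{remark}\label{vanish}
Let $E$ be a sheaf. For general $\Lambda$, the derived restriction $E|_\Lambda$ is a sheaf, and it is torsion-free or reflexive if $E$ is \cite[Section 1.1]{HL}. By (5), $h^i_m(E)=0$ unless $0\le i\le m$. Likewise, for $j\gg0$:
\begin{itemize}
\item $h^i_m(E(j))=0$ for $i>0$;
\item $h^0_m(E(-j))=0$ if $E$ is torsion-free;
\item $h^1_m(E(-j))=0$ if $E$ is reflexive and $m\ge2$.
\end{itemize}
\end{remark}

\subsection{Regular covers}
Let $H^i_m(E)$ be the image of $yE[i]$ in the quotient of $\Ab$ by the Serre subcategory $\{\lambda_m=0\}$. These functors take triangles to long exact sequences, and $H^i_m(E)=0$ if and only if $h^i_m(E)=0$.

\begin{definition}
An object $A\in D$ is \emph{regular at level $m$} if $h^i_m(A(-j))=0$ whenever $i>j\ge0$.
\end{definition}

Regular objects are closed under extensions, and if $A$ is regular then so is $A(-1)[1]$. The Koszul complex resolves $\OO(1)$ by sums of the line bundles $\OO(-p)$, placed in degree $-p$ for $0\le p\le n$. Tensoring it with $A$ shows that
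\begin{equation}\label{koszul}
h^i_m(A(1))=0\quad\text{for $i>0$, if $A$ is regular at level $m$.}
\end{equation}

\begin{proposition}\label{cover}
For every $E\in D$ and $1\le m\le n$, there is a map $A\to E$ which is surjective on $H^0_m$, with $A$ regular at level $m$.
\end{proposition}

\begin{proof}
For $m=n$ take $A=H^0(E)\otimes\OO$. Assume the statement at level $m$, and write $\lambda,\partial,\kappa$ for $\lambda_m,\partial_m,\kappa_m$. Given $E$, we will construct a triangle $A\to E\to Q\to A[1]$ such that $A[-1]$ is regular at level $m-1$ and $h^{-1}_{m-1}(Q)=0$. This proves the statement at level $m-1$ for the arbitrary object $E[-1]$. We will repeatedly use that $\partial\ge0$ on objects with $\lambda=0$.

\emph{Step 1: the triangle.} Call $M\subset yE$ \emph{optimal} if $\partial(M)=\kappa(E)$. In that case $\partial\ge0$ on the quotients of $M$, and $\partial\le0$ on the subobjects of $yE/M$.

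Choose $A_0\to E$ with optimal image in $yE$. By the inductive hypothesis for $A_0(-1)$, there is a map $A_1\to A_0$ such that $A_1(-1)$ is regular at level $m$ and $H^0_m(A_1(-1))\to H^0_m(A_0(-1))$ is surjective. Replacing the image $M$ of $yA_0$ by that of $yA_1$ preserves $\lambda(M(-1))$ and does not increase $\lambda(M)$. So $A_1\to E$ also has optimal image.

Complete this map to a triangle $\Phi\to A_1\to E\to\Phi[1]$. Choose $P\to\Phi$, surjective on $H^0_m$, with $P$ regular at level $m$. Let $A$ be the cone of $P\to A_1$. By the octahedral axiom, $A_1\to E$ factors through a map $A\to E$ whose cone $Q$ satisfies $Q[-1]\cong\operatorname{cone}(P\to\Phi)$. We have the following properties.
\begin{enumerate}
\item[(a)] $A(-1)$ is regular at level $m$, being an extension of $P(-1)[1]$ by $A_1(-1)$.
\item[(b)] $h^{-1}_m(Q)=0$, because $H^0_m(P)\to H^0_m(\Phi)$ is surjective and $H^1_m(P)=0$.
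\item[(c)] The image $M$ of $yA\to yE$ is optimal. Indeed, it contains the image of $yA_1$, and the quotient is a subquotient of $yP[1]$, which has $\lambda=0$.
\end{enumerate}

\emph{Step 2: $A[-1]$ is regular at level $m-1$.} We must show that $h^i_{m-1}(A(-j))=0$ for $i\ge j\ge0$. By Lemma \ref{props}(4),
\[
h^i_{m-1}(A(-j))\le h^i_m(A(-j))+h^{i+1}_m(A(-j-1)).
\]
The second term vanishes by (a). The first vanishes by (a) if $j\ge1$, and by \eqref{koszul} if $j=0<i$.

It remains to treat $i=j=0$. The kernel of $yA\to M$ is a quotient of $yQ[-1]$, so it has $\lambda=0$ by (b). Together with (c), this shows that $\partial\ge0$ on every quotient of $yA$. Hence $\kappa(A)=\partial(yA)$. Also $\kappa(A[1])\le h^1_m(A(-1))=0$. Now \eqref{hi} gives $h^0_{m-1}(A)=0$.

\emph{Step 3: $h^{-1}_{m-1}(Q)=0$.} By (b) we have $\kappa(Q[-1])=\partial(yQ[-1])$, so \eqref{hi} gives $h^{-1}_{m-1}(Q)=\kappa(Q)$. There is an exact sequence
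\[
0\to yE/M\to yQ\to yA[1].
\]
We have $\partial\le0$ on the subobjects of $yE/M$ by (c), and on those of $yA[1]$ because $h^1_m(A(-1))=0$. Therefore $\kappa(Q)=0$.
\end{proof}

\subsection{Lines and planes}
We now compute $h^0_1$ and $h^0_2$ in terms of subobjects on $\PP^n$.

\begin{proposition}\label{maxformula}
Let $\mathcal B$ be the heart of a bounded t-structure on $D$, and suppose that $h^i_m$ vanishes on $\mathcal B$ for $i\ne0,1$. Then for $E\in\mathcal B$,
\[
h^0_m(E)=\max\{\chi_m(I): I\subset E\text{ in }\mathcal B\}.
\]
\end{proposition}

\begin{proof}
For $I\subset E$ we have $\chi_m(I)\le h^0_m(I)\le h^0_m(E)$.

Conversely, take $A\to E$ as in Proposition \ref{cover}, and truncate with respect to $\mathcal B$. Since $H^i_m(\tau_{\ge1}A)=0$ for $i\le0$, we have $H^0_m(\tau_{\le0}A)=H^0_m(A)$ and $H^1_m(\tau_{\le0}A)\subset H^1_m(A)=0$. The map $\tau_{\le0}A\to E$ factors through the zeroth cohomology object of $A$; let $I\subset E$ be the image of that object. Then $H^0_m(I)\to H^0_m(E)$ is surjective. The fiber of $\tau_{\le0}A\to I$ lies in degrees $\le0$, so $H^2_m$ vanishes on it, and hence $H^1_m(I)=0$. Thus $\chi_m(I)=h^0_m(I)\ge h^0_m(E)$.
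\end{proof}

\begin{corollary}\label{plane}
\leavevmode
\begin{enumerate}
\item If a sheaf $E$ has slopes $\le-1$, then $h^0_1(E)=h^0_2(E)=0$.
\item If a sheaf $E$ has slopes $\ge-2$, then $h^2_2(E)=0$.
\item If $G\in\Coh^{j-2}$, then $h^0_2(G(-j))=\max\{\pr{q_j}{I}: I\subset G\text{ in }\Coh^{j-2}\}$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Remark \ref{vanish}, Proposition \ref{maxformula} applies to the category of sheaves with $m=1$. So $h^0_1(E)$ is the maximum of $r+c$ over the subsheaves of $E$. It is zero if $E$ has slopes $\le-1$. If $E$ has slopes $\ge-1$, it equals $\chi_1(E)$, so that $h^1_1(E)=0$.

In case (1), Lemma \ref{props}(2) now gives $h^0_2(E)\le h^0_2(E(-1))\le\cdots$. In case (2), Lemma \ref{props}(3) gives $h^2_2(E)\le h^2_2(E(1))\le\cdots$. Both sequences are eventually zero by Remark \ref{vanish}.

By (1) and (2), Proposition \ref{maxformula} applies to $\Coh^{-2}$ with $m=2$. Twisting gives (3).
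\end{proof}

\section{Bounding the discriminant}\label{bounds}

\begin{notation}
Fix an integer $k\ge1$ and a real number $0\le\theta\le\frac1{n-1}$. Define $R$ and $d$ by the formulas of Theorem \ref{B}, and put
\[
s=k+\theta,\qquad \gamma=(1+\theta)[\OO(k)]-\theta[\OO(k-1)]\in K(\PP^n)_{\mathbb R}.
\]
Then $(r,c,2e)(\gamma)=(1,s,ds)$ and $\chi(\gamma)=R+1$. For an integer $0\le x\le k-1$, put
\[
L_x=(t-k+1)(t-k)+\eta_x(t-s),\qquad \eta_x=\frac{(k-1-x)(k-x)}{s-x}.
\]
Then $0\le\eta_x\le\eta_0$ and $\pr{L_x}{\gamma}=0$. Since $L_x(x)=0$ and $L_x(k)\le0$, we can write
\[
L_x=(t-x)(t-d_x)\quad\text{with }d_x\ge k.
\]
In particular $L_0=t(t-d)$. When $\theta=0$ we have $d_x=d=s=k$.
\end{notation}

\begin{definition}
The pair $(k,\theta)$ is \emph{good} if $\pr{L_x}{F}\le0$ for every integer $0\le x\le k-1$ and every sheaf $F$ with slopes in $[x,s]$.

A nonzero reflexive sheaf $K$ with slopes in $[-1,0)$ is \emph{minimal} if $\pr{L_0}{S}\le0$ for every subobject $S\subset K[1]$ in $\Coh^0$.
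\end{definition}

By \eqref{BG}, every pair $(k,0)$ is good. We will see later that all pairs are good.

\subsection{The main estimate}

\begin{proposition}\label{main}
Suppose that $(k,\theta)$ is good and $K$ is minimal. Put $a=-c(K)/s$ and $w=h^1(K(-k))$. Then $w\le a(1+\theta)$, and
\[
r(K)+h^1(K)\ \le\ aR-\bigl(a(1+\theta)-w\bigr)+\tfrac12\pr{L_0}{K[1]}.
\]
\end{proposition}

\begin{proof}
Put $G=K[1]$, so that $c(G)=as$ and $\pr{L_0}{G}\le0$. We compare the numbers
\[
f_m(j)=h^1_m(K(-j))=h^0_m(G(-j))\qquad\text{and}\qquad g_m(j)=\chi_m(\gamma(-j)).
\]
For $m\ge2$ we have $g_m(j)=g_m(j+1)+g_{m-1}(j)$, $g_m(k+1)=0$ and $g_m(k)=1+\theta$.

\emph{Step 1: the twists $j=0,1$ at level two.} By Corollary \ref{plane}, the numbers $h^2_2(K)$, $h^2_2(K(-1))$ and $h^0_2(K(-1))$ vanish. Hence $\psi_2(G)=\pr{q_0}{G}$ and $f_2(1)=\pr{q_1}{G}$. Since $2q_0=2+(d+3)t+L_0$ and $2q_1=(d+1)t+L_0$, we obtain
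\begin{equation}\label{start}
\psi_2(G)=-r(K)+a\,(g_2(0)-1)+\tfrac12\pr{L_0}{G},\qquad f_2(1)\le a\,g_2(1).
\end{equation}

\emph{Step 2: $f_2(j)\le a\,g_2(j)$ for $2\le j\le k+1$.} Put $x=j-2$. Then $G\in\Coh^x$. By Corollary \ref{plane}(3), we must show that $\pr{q_j}{I}\le a\pr{q_j}{\gamma}$ for every subobject $I\subset G$ in $\Coh^x$.

Write $G/I=K'[1]$. Let $T\subset K'$ be the part of the Harder--Narasimhan filtration with positive slopes, so that $T$ has slopes in $(0,x]$. The map $K\to K'/T$ has kernel with negative slopes. Its cokernel is a quotient of $\mathcal H^0(I)$, and so has positive slopes. The cone $S$ of this map is therefore a subobject of $G$ in $\Coh^0$, and $[I]=[S]+[T]$. We have $\pr{L_0}{S}\le0$ and $c(S)\le c(G)$. Applying \eqref{BG} to $T$, and using $0\leq x\le d$, we get
\begin{align}
\pr{L_0}{I}&\le0,\label{I1}\\
\pr{t(t-x)}{I}&\le\pr{L_0}{S}+(d-x)\,c(S)\le(d-x)\,as=a\pr{t(t-x)}{\gamma}.\label{I2}
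\end{align}

Next we show that $\pr{L_x}{I}\le0$. Let $I'\subset I$ be the preimage of the part of $\mathcal H^0(I)$ with slopes $>s$. Then $I/I'$ is a sheaf with slopes in $(x,s]$, so $\pr{L_x}{I/I'}\le0$ by goodness. The sheaf $\mathcal H^{-1}(I')$ has slopes $\le s$ and $\mathcal H^0(I')$ has slopes $>s$, so $\pr{t-s}{I'}\ge0$. Since \eqref{I1} applies to $I'$ as well,
\[
\pr{L_x}{I'}=\pr{L_0}{I'}-(\eta_0-\eta_x)\pr{t-s}{I'}\le0.
\]

Finally,
\[
2q_j=(t-x)(t-x-1)=(1-\beta)\,t(t-x)+\beta L_x,\qquad \beta=\frac{x+1}{d_x}\in[0,1].
\]
The claim now follows from \eqref{I2} and $\pr{L_x}{I}\le0=\pr{L_x}{\gamma}$.

\emph{Step 3: from level two to level $n$.} Step 2 gives $f_2(k+1)=0$. By Lemma \ref{props}(3) and Corollary \ref{plane}(1), we have $f_2(j+1)\le f_2(j)$ for $j\ge1$. So $f_2(j)=0$ for all $j>k$. By Lemma \ref{props}(2),
\[
f_m(j)\le f_m(j+1)+f_{m-1}(j),
\]
and $f_m(j)=0$ for $m\geq 2$ and $j\gg0$ by Remark \ref{vanish}. Induction on $m$ gives $f_m(j)=0$ for all $m\ge2$ and $j>k$.

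Put $u_m(j)=a\,g_m(j)-f_m(j)$ for $1\le j\le k+1$. Then $u_2(j)\ge0$, $u_m(k+1)=0$, and
\[
u_m(j)\ge u_m(j+1)+u_{m-1}(j)\qquad(3\le m\le n,\ 1\le j\le k).
\]
So all the $u_m(j)$ are nonnegative. Since $n\ge3$, we also get
\[
u_n(1)\ge u_n(k)=a(1+\theta)-w\ge0.
\]
By Lemma \ref{props}(1), $\psi_m(G)\le f_m(1)+\psi_{m-1}(G)$. Summing over $3\le m\le n$ and using \eqref{start} gives
\[
\psi_n(G)\le-r(K)+a\,(g_n(0)-1)-u_n(1)+\tfrac12\pr{L_0}{G}.
\]
Here $g_n(0)-1=R$, and $\psi_n(G)=h^1(K)$ because $H^0(K)=0$.
\end{proof}

\subsection{The inequalities}
The next lemma reduces a hypothetical counterexample to a minimal sheaf.

\begin{lemma}\label{reduce}
Let $F$ be semistable of slope $\mu\in(0,1]$, with $\Delta(F)<\mu(\mu+d)/2$. Then there is a minimal sheaf $K$ with $\mu(K)\ge-\mu$ and $\pr{L_0}{K[1]}<0$. If $\theta=0$, we may also require that $H^1(K(-k))=0$.
\end{lemma}

\begin{proof}
The hypothesis says that $2e(F)+d\,c(F)>0$, so $\pr{L_0}{F^\vee[1]}<0$. Consider the quotients $K[1]$ of $F^\vee[1]$ in $\Coh^0$. By Lemma \ref{subquot}, each such $K$ has slopes in $[-\mu,0]$. The integer $-c(K)$ lies in $[0,c(F)]$, and the integer $2e(K)$ is at most $-c(K)$ by \eqref{BG}. Hence
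\[
\pr{L_0}{K[1]}=-2e(K)+d\,c(K)
\]
attains a minimum, which is negative. Among the quotients attaining it, choose one with $-c(K)$ least.

Dividing $K$ by its Harder--Narasimhan factor of slope zero gives a further quotient of $K[1]$ in $\Coh^0$, and so does passing to the double dual. Neither operation changes $c(K)$ or decreases $e(K)$. We may therefore assume that $K$ is reflexive with slopes in $[-\mu,0)$. It is nonzero because the minimum is negative. It is minimal, since dividing by a subobject $S$ with $\pr{L_0}{S}>0$ would lower the minimum.

Now let $\theta=0$, and let $S$ be the image in $\Coh^0$ of a map $\OO(k)\to K[1]$. By Lemma \ref{subquot}, the kernel is a sheaf with slopes in $(0,k]$. As $\pr{L_0}{\OO(k)}=0$, \eqref{BG} gives $\pr{L_0}{S}\ge0$. So $K[1]/S$ also attains the minimum, and our choice of $K$ forces $c(S)=0$. Since $K$ has negative slopes, it follows that $\mathcal H^{-1}(S)=0$ and that $S$ is a sheaf supported in codimension at least two. Then $\Ext^1(S,K)=0$, because $K$ is reflexive. Thus the map $\OO(k)\to K[1]$ is zero.
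\end{proof}

\begin{proof}[Proof of the inequality in Theorem \ref{A}]
Take $\theta=0$, so that $R=N-1$. Suppose that $F$ is semistable of slope $0<\mu\le k/(N-2)\le 1$, and that $\Delta(F)<\mu(\mu+k)/2$. Let $K$ be given by Lemma \ref{reduce}. Proposition \ref{main}, with $w=0$, gives $r(K)<a(N-2)$. Hence
\[
\mu\ge-\mu(K)=\frac{ak}{r(K)}>\frac k{N-2},
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of the inequality in Theorem \ref{B}]
We first check that $(k,\theta)$ is good. Let $F$ be semistable with slope in $[x,s]$. If $\mu(F)\le k$, then $\pr{L_x}{F}\le0$ by \eqref{BG}. Otherwise $F(-k)$ has slope in $(0,\frac1{n-1}]$. The case $k=1$ of the inequality just proved then gives $\pr{(t-k+1)(t-k)}{F}\le0$. Also $\eta_x\pr{t-s}{F}\le0$, and adding gives $\pr{L_x}{F}\le0$.

Now suppose that $F$ is semistable of slope $0<\mu\le s/R\le 1$ and violates the inequality. Lemma \ref{reduce} and Proposition \ref{main} give a minimal sheaf $K$ with $r(K)<aR$. Then $\mu\ge as/r(K)>s/R$, a contradiction.
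\end{proof}

\subsection{Extremal bundles}
The main estimate also proves the semistability of the bundles which attain the bounds. For Steiner bundles this is known; see \cite[Section 5]{CHS} and the work of Brambilla and Huizenga cited there. For $M_k$ it is due to Flenner \cite{Fle}.

\begin{lemma}\label{kernel}
Let $V$ be a semistable bundle of slope $s$, generated by a subspace $B\subset H^0(V)$, and let $K=\ker(B\otimes\OO\to V)$. If $\mu(K)\ge-1$, then the first Harder--Narasimhan factor $K_1\subset K$ is minimal.
\end{lemma}

\begin{proof}
A saturated subsheaf of $B\otimes\OO$ of degree zero is a trivial summand, and $H^0(K)=0$. So $K$ has negative slopes. Thus $K_1$ is reflexive and semistable with slope in $[-1,0)$, and $K_1[1]\subset K[1]$ in $\Coh^0$. In $\Coh^0$ there is an exact sequence
\[
0\to V\to K[1]\to B\otimes\OO[1]\to0,
\]
so it suffices to show that $L_0$ is nonpositive on the subobjects of the two outer terms. For $V$, this follows from Lemma \ref{subquot}(2) and the goodness of $(k,\theta)$. If $S\subset B\otimes\OO[1]$ has quotient $K'[1]$, then all slopes of $K'$ are zero by Lemma \ref{subquot}(1). Hence $\pr{L_0}{S}=\pr{L_0}{K'}\le0$ by \eqref{BG}.
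\end{proof}

\begin{proof}[Proof of equality in Theorem \ref{A}]
Take $\theta=0$ and $\epsilon\in\Sigma_N$. By Section \ref{kron}, for a suitable integer $b\ge2$ the general map
\[
\tau:\CC^b\otimes H^0(\OO(k))\to\CC^{\epsilon b}
\]
is a semistable Kronecker module. Its kernel $B$ is a general subspace of $H^0(\OO(k)^b)$ of dimension $(N-\epsilon)b\ge b+n$, so it generates $\OO(k)^b$. The kernel bundle $K$ has slope $-k/(N-1-\epsilon)$. We have $H^1(K(-k))=\CC^b$ and $H^1(K)=\CC^{\epsilon b}$, and multiplication by forms of degree $k$ is given by $\tau$.

Apply Proposition \ref{main} to the sheaf $K_1$ of Lemma \ref{kernel}. Since $H^0((K/K_1)(-k))=0$, the space $H^1(K_1(-k))$ is a subspace $W\subset\CC^b$ of dimension $w$. The image of $H^1(K_1)$ in $H^1(K)$ contains $\tau(W\otimes H^0(\OO(k)))$, so $h^1(K_1)\ge\epsilon w$. As $w\le a$, we get
\[
r(K_1)\le a(N-2)+(1-\epsilon)w\le a(N-1-\epsilon).
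\]
This says that $\mu(K_1)\le\mu(K)$, so $K$ is semistable. Its dual has $2e=-kc$, which is the required equality.
\end{proof}

\begin{proof}[Proof of equality in Theorem \ref{B}]
The case $k=1$ of the previous proof gives a semistable bundle of slope $\theta=1/(n-\epsilon)$ which is the cokernel of an injection $\OO(-1)^b\to\OO^{b+\rho}$. Let $V$ be its twist by $\OO(k)$. Then $V$ is globally generated, $[V]=\rho\gamma$ and $h^0(V)=\rho(R+1)$. Take $B=H^0(V)$ in Lemma \ref{kernel}, so that $\mu(K)=-s/R$. Proposition \ref{main} gives $r(K_1)\le aR$, that is, $\mu(K_1)\le\mu(K)$. So $K$ is semistable, and its dual has $2e=-dc$.
\end{proof}

\subsection{Explicit computations}\label{explicit}
Table \ref{tab} lists the first cases of Theorem \ref{A}. In each row, $\delta_n(\mu)=\mu(\mu+k)/2$ at the listed slopes and at every rational point of the interval.

\begin{table}[ht]
\renewcommand{\arraystretch}{1.3}
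\begin{tabular}{|c|c|c|c|c|}\hline
$n$&$k$&$N$&discrete slopes&interval\\ \hline
3&1&4&$1/3,\ 4/11,\ 15/41,\dots$&$(0.3660\ldots,\ 1/2]$\\ \hline
3&2&10&$2/9,\ 20/89,\dots$&$(0.2247\ldots,\ 1/4]$\\ \hline
3&3&20&$3/19,\ 60/379,\dots$&$(0.1583\ldots,\ 1/6]$\\ \hline
3&4&35&$2/17,\ 140/1189,\dots$&$(0.1177\ldots,\ 4/33]$\\ \hline
4&1&5&$1/4,\ 5/19,\dots$&$(0.2637\ldots,\ 1/3]$\\ \hline
4&2&15&$1/7,\ 30/209,\dots$&$(0.1435\ldots,\ 2/13]$\\ \hline
\end{tabular}
\medskip
\caption{Slopes at which Theorem \ref{A} is sharp.}\label{tab}
\end{table}

\begin{example}
On $\PP^3$, the exceptional bundles of slopes $1/3$, $4/11$, $15/41$, $2/9$, $20/89$ and $3/19$ listed in \cite{Gou} attain the bound of Theorem \ref{A}. The one of slope $7/33$ attains the bound of Theorem \ref{B}, with $(k,\theta)=(2,\frac13)$. For $k\ge4$, the extremal bundle $M_k^\vee$ has $\chi(M_k^\vee,M_k^\vee)=1+N\binom{k-1}{3}$, so it is not exceptional.
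\end{example}

\begin{example}
For $n=3$ and $k=4$, Theorem \ref{B} gives
\[
\delta_3(\mu)=\frac{\mu^2}2+\frac{\mu+6}{26}\qquad\text{for rational }\mu\in\left[\tfrac9{83},\ 0.1105\ldots\right).
\]
\end{example}

\begin{remark}
Write $\mu_{k,\theta}=(k+\theta)/R$. As $k\to\infty$,
\[
\mu_{k,0}\sim n!\,k^{1-n},\qquad \frac{\mu_{k,\theta}}{\mu_{k,0}}=1-\frac{(n-1)\theta}k+O(k^{-2}),\qquad \frac{\mu_{k+1,0}}{\mu_{k,0}}=1-\frac{n-1}k+O(k^{-2}).
\]
So the proportion of $[\mu_{k+1,0},\mu_{k,0}]$ filled by the $k$th interval of Theorem \ref{B} tends to $\frac1{n-1}-\frac1{n-\epsilon_{n+1}}$. This is the positive density mentioned in the introduction. Theorem \ref{A} gives $\delta_n(\mu)\ge\mu(\mu+k)/2$ on all of $[\mu_{k+1,0},\mu_{k,0}]$, with equality at the right endpoint. This proves \eqref{asymp}.
\end{remark}

\section{Syzygy bundles}\label{syz}

We finish by examining the case of equality in Proposition \ref{main} when $\theta=0$.

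\begin{proof}[Proof of Theorem \ref{C}]
Put $K=F^\vee$. We have $e(F^{\vee\vee})\ge e(F)$, and Theorem \ref{A} applied to $F^{\vee\vee}$ gives the reverse inequality. Hence $\pr{L_0}{K}=0$.

Let $S\subset K[1]$ be a subobject in $\Coh^0$, with quotient $K'[1]$. The Harder--Narasimhan factors of $K'$ have slopes in $[-\mu,0]$. The functional $L_0$ is nonpositive on each of them: for a factor of slope zero this is \eqref{BG}, and for the others it follows from Theorem \ref{A} applied to the dual. Thus $\pr{L_0}{S}=\pr{L_0}{K'}\le0$, and $K$ is minimal.

Since $r(K)=a(N-1)$, Proposition \ref{main} gives
\[
h^1(K)=0\qquad\text{and}\qquad h^1(K(-k))=a.
\]
In particular $a$ is an integer, so the rank of $F$ is divisible by $N-1$.

The bundle $M_k^\vee$ is the case $\epsilon=0$ of the construction in Section \ref{bounds}, so it is semistable and attains the bound. Each of its Jordan--H\"older factors satisfies $2e+kc\le0$, and these quantities sum to zero. So each factor attains the bound, and therefore has rank divisible by $N-1=r(M_k)$. This recovers the known stability of $M_k$.

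Applying $\Hom(-,K)$ to the sequence $0\to M_k\to\OO^N\to\OO(k)\to0$, and using $H^0(K)=H^1(K)=0$, we find that $\Hom(M_k,K)\cong H^1(K(-k))$ has dimension $a$. The bundle $M_k$ is stable and $K$ is semistable of the same slope, so the evaluation map
\[
M_k\otimes\Hom(M_k,K)\to K
\]
is injective. Both sides are reflexive of the same rank and degree, so it is an isomorphism.
\end{proof}

\end{document}
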